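\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\tM}{\widetilde M}
\newcommand{\tU}{\widetilde U}
\newcommand{\tP}{\widetilde P}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\msh}{\mu\mathrm{sh}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\MS}{SS}
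\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\colim}{colim}

\title[The chord conjecture for slow manifolds and Seifert manifolds]{The Arnol'd chord conjecture for cosphere bundles of slow manifolds and Seifert manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Arnol'd chord conjecture for $ST^*M$, with a uniform bound on the shortest chord, whenever the fundamental group and the mod $2$ loop space homology of $M$ grow polynomially. We also prove the conjecture for the cosphere bundle of every closed Seifert fibered $3$-manifold.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{Reeb chord} of a Legendrian submanifold is a Reeb trajectory of positive length with both ends on it. The following conjecture goes back to Arnol'd \cite{Arn}.

\begin{conjecture}
On a closed contact manifold, each closed Legendrian submanifold has a Reeb chord for each choice of contact form.
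\end{conjecture}

This is a theorem in dimension three (Hutchings--Taubes \cite{HT}), for boundaries of subcritical Weinstein domains (Mohnke \cite{Moh}) and of Liouville domains with vanishing symplectic cohomology (Zhou \cite{Zho}), and for Brieskorn manifolds and many prequantization bundles (Shelukhin \cite{She}). In a cosphere bundle $ST^*M$ it is known for conormals \cite{BCS}. For arbitrary Legendrians, Guo and Zhou \cite{GZ} proved it when $M$ is $T^3$, $S^3$ or $S^1\times S^2$. Bro\'ci\'c and Cant \cite{BC} proved it under an invertibility condition on the BV algebra $SH^*(T^*M)$, and deduced it whenever $M$ admits a submersion from a product of spheres. The compact rank one symmetric spaces are covered by \cite{She}, and a sheaf-theoretic sufficient condition appears in \cite[Appendix B]{HSW}.

Here we show that a growth condition suffices. Adapting terminology from \cite{FLS}, call a closed connected manifold $M$ \emph{$2$-slow} if $\pi_1(M)$ is virtually nilpotent and $\sum_{i\le d}\dim H_i(\Omega_0M;\F)$ is bounded by a polynomial in $d$. Here $\Omega_0M$ is the space of contractible based loops.

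\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold that is $2$-slow, or that admits a submersion from a $2$-slow manifold. For every contact form $\alpha$ on $ST^*M$ there is a constant $C(\alpha)$ such that every closed Legendrian $\Lambda\subset ST^*M$ has a Reeb chord of length at most $C(\alpha)$.
\end{theorem}

Spheres, compact connected Lie groups \cite{Bott} and infranilmanifolds are $2$-slow. By the Eilenberg--Moore spectral sequence, so is every simply connected closed manifold whose mod $2$ cohomology ring is a complete intersection. The class is closed under products. Theorem~\ref{thm:main} therefore covers all the manifolds named in the cosphere bundle results above, together with all homogeneous spaces and biquotients of compact Lie groups. It also covers the nilmanifolds other than tori, whose fundamental groups rule out a submersion from a product of spheres.

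The proof uses microlocal sheaves. If $\Lambda$ has no short chords, Guillermou's doubling construction \cite{Gui,NS,KL} gives a sheaf that is orthogonal to all local systems and whose endomorphism ring remains $H^*(\Lambda;\F)$ under a long stretch of the Reeb flow. This sheaf plays the role of Mohnke's Lagrangian $\Lambda\times S^1$. The Hochschild cohomology of $C_*(\Omega M)$ acts on it after wrapping, in the sense of Tamarkin \cite{Tam} and Kuo \cite{Kuo}. Since $H^*(\Lambda;\F)$ is finite, each class satisfies a polynomial equation there. When $M$ is $2$-slow, finitely many such equations cut the diagonal bimodule down to finite rank. The wrapped sheaf is then a retract of a local system, which is impossible.

Sheaves also apply to some manifolds whose fundamental groups grow exponentially.

\begin{theorem}\label{thm:seifert}
The chord conjecture holds for $ST^*M$ for every closed Seifert fibered $3$-manifold $M$.
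\end{theorem}

For $M=S^1\times\Sigma$ with $\Sigma$ hyperbolic, this settles the cases of Legendrian tori and Klein bottles left open in \cite{GZ}. The proof shares its main step with the next result.

\begin{theorem}\label{thm:thin}
Let $M$ be closed and connected, let $\Lambda\subset ST^*M$ be a closed connected Legendrian, and let $\pi_\Lambda$ be the image of $\pi_1(\Lambda)$ in $\pi_1(M)$. Then $\Lambda$ has a Reeb chord for every contact form in each of the following cases:
\begin{enumerate}
\item $M$ has negative sectional curvature, and $\pi_\Lambda$ lies in a quasiconvex subgroup of infinite index;
\item $M$ is aspherical and fibers over $S^1$ with connected fiber $\Sigma$, and $\pi_\Lambda\subset\pi_1(\Sigma)$;
\item $M$ is a hyperbolic $3$-manifold, and $\pi_\Lambda$ has infinite index.
\end{enumerate}
\end{theorem}

Case (1) includes all Legendrian spheres and tori over negatively curved manifolds.

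\begin{remark}
Theorem~\ref{thm:seifert} accounts for six of Thurston's eight geometries, three of which were treated in \cite{GZ}. We do not prove the conjecture for all cosphere bundles. In particular, for Sol and hyperbolic $3$-manifolds we obtain only the cases in Theorem~\ref{thm:thin}. No uniform length bound is claimed in Theorems~\ref{thm:seifert} and~\ref{thm:thin}.
\end{remark}

\section{Sheaves}\label{s2}

This section recalls the microlocal tools we need and then attaches a sheaf to a Legendrian without chords.

\subsection{Conventions}
Let $K=\F[u^{\pm1}]$ with $\deg u=1$ and zero differential. We write $\Sh(X)$ for the stable $\infty$-category of sheaves of dg $K$-modules on a manifold $X$. The theory of \cite{KS} is available with such coefficients; see \cite[\S2]{KL}. Every $K$-module $E$ is a direct sum of copies of $K$. Its \emph{rank} is the dimension of the $\F$-vector space $H(E):=H^0(E)$. Multiplication by $u$ identifies the shift with the identity, so we omit shifts and orientation sheaves. The symbols $\Hom$ and $\End$ refer to homotopy categories, and $H^*(\Lambda)$ is the total mod $2$ cohomology ring.

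Let $\MS^\infty(F)\subset ST^*X$ be the microsupport at infinity. For closed $Z\subset ST^*X$, the sheaves with $\MS^\infty(F)\subset Z$ form a subcategory $\Sh_Z(X)$ closed under limits and colimits. The category of local systems is $\Loc(X)=\Sh_\emptyset(X)$. For connected $X$ it is the category of modules over $C_*(\Omega X;K)$. We call $F$ \emph{left orthogonal} if $\Hom(F,L)=0$ for all local systems $L$, and \emph{right orthogonal} if $\Hom(L,F)=0$ for all such $L$.

Throughout, $M$ is closed and connected of dimension $n$. Up to sign, a contact form on $ST^*M$ corresponds to a positive function $h$ on $T^*M\setminus0$, homogeneous of degree one. Its Hamiltonian flow $\phi_t$ induces the Reeb flow. We put $\Lambda_t=\phi_t(\Lambda)$.

\subsection{Quantization of contact isotopies}
Let $\psi_t$ be a contact isotopy of $ST^*M$ with homogeneous Hamiltonian $h_t\ge0$. Guillermou, Kashiwara and Schapira \cite{GKS} construct a sheaf $\cK^\psi$ on $M\times M\times\R$ whose slice at $t=0$ is $K_\Delta$. The nonzero covectors in its microsupport are
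\begin{equation}\label{eq:gks}
(\psi_t(\xi),-\xi,t,\tau),\qquad \xi\ne0,\quad \tau=-h_t(\psi_t(\xi)).
\end{equation}
Convolution with the slice $\cK^\psi_t$ is an autoequivalence $T_t^\psi$ of $\Sh(M)$ that moves $\MS^\infty$ by $\psi_t$. Since $\tau\le0$, there are \emph{continuation maps} $\cK^\psi_s\to\cK^\psi_t$ for $s\le t$. For the Reeb flow we write $\cK_t$ and $T_t$. In this case $\cK_s\circ\cK_t\cong\cK_{s+t}$, compatibly with continuation.

We use the following standard facts. For (1) and (2) see \cite{GKS}, \cite[\S3]{Kuo} and \cite{KL}. Part (3) is Tamarkin's estimate for nonproper direct images \cite[Theorem 1.16]{GS}, applied to $\colim_tG_t\cong\mathrm{pr}_!(\mathcal G_{X\times(a,\infty)})$.

\begin{proposition}\label{prop:std}\leavevmode
\begin{enumerate}
\item Let $S\subset ST^*M$ be a closed set containing the supports of $h_s$ for $0\le s\le t$. The cone of $F\to T_t^\psi F$ lies in $\Sh_S(M)$, and it vanishes if $\MS^\infty(F)\cap S=\emptyset$.
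\item If $\MS^\infty(F)\cap\phi_s(\MS^\infty(G))=\emptyset$ for $0<s\le t$, then $\Hom(F,G)\to\Hom(F,T_tG)$ is bijective.
\item Let $\mathcal G\in\Sh(X\times\R)$ have microsupport in $\{\tau\le0\}$ and slices $G_t$, and let $a\in\R$. Every covector in $\MS(\colim_{t\to\infty}G_t)$ is a limit of covectors $\xi_i$ with $(\xi_i,t_i,\tau_i)\in\MS(\mathcal G)$, $t_i\ge a$ and $\tau_i\to0$.
\end{enumerate}
\end{proposition}

Suppose that $G\to T_t^\psi G$ is an isomorphism, as it is for a local system. Since continuation is natural and $T^\psi_t$ is an equivalence, continuation then induces
\begin{equation}\label{eq:fixed}
\Hom(T_t^\psi F,G)\xrightarrow{\ \cong\ }\Hom(F,G).
\end{equation}

Let $\widehat F\in\Ind(\Sh(M))$ be the ind-object $F\to T_1F\to T_2F\to\cdots$. The functor $F\mapsto\widehat F$ is exact, and the group law gives
\begin{equation}\label{eq:hom}
\Hom(\widehat F,\widehat G)=\colim_t\Hom(F,T_tG).
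\end{equation}
It matters below that $\widehat F$ can be nonzero even when the actual colimit $T_\infty F:=\colim_tT_tF$ vanishes.

\begin{lemma}\label{lem:isotopy}
If a diffeomorphism $\rho$ of $M$ is isotopic to the identity, then $\widehat F\cong\widehat{\rho^*F}$, naturally in $F$.
\end{lemma}

\begin{proof}
Let $a\colon M\times\R_s\to M$ be an isotopy from the identity to $\rho$, stationary outside $[0,1]$. Put $F'=\mathrm{pr}_*((a^*F)_{M\times[0,1]})$. By \eqref{eq:gks}, the sheaf $\cK\circ a^*F$ on $M\times\R_t\times\R_s$ has microsupport in a cone $\{|\sigma|\le-c\tau\}$, where $\sigma$ is dual to $s$. Tamarkin's torsion lemma (see \cite{GS} and \cite[\S4.1]{AI}) says that the direct image of such a sheaf over a bounded half-open $s$-interval is killed by a sufficiently long continuation map in $t$. Hence the fibers of the two restriction maps $F\leftarrow F'\to\rho^*F$ give the zero ind-object.
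\end{proof}

\subsection{The wrapped diagonal}
Let $R=C_*(\Omega M;K)$, and identify $\Loc(M\times M)$ with the category of $R$-bimodules. Let $\cT$ be its smallest full stable subcategory containing the diagonal bimodule $R$. Let $\widehat\cK\in\Ind(\Sh(M\times M))$ be the ind-object $(\cK_t)_t$, and let $\widehat\cT$ be the full stable subcategory it generates. Write $|B|$ for the actual colimit of an ind-object $B$. The next statement is a version for kernels of Kuo's description of wrapped sheaves \cite{Kuo}.

\begin{proposition}\label{prop:diag}
The functor $|\cdot|$ restricts to an equivalence $\widehat\cT\to\cT$ sending $\widehat\cK$ to $R$. If $B\in\widehat\cT$ and the local system $|B|$ has finite rank, then $B$ is a retract of the constant ind-object $|B|$.
\end{proposition}

\begin{proof}
Put $\cK_\infty=|\widehat\cK|$. In \eqref{eq:gks} we have $|\tau|=h(\xi)=h(\phi_t(\xi))$. So $\cK_\infty$ is a local system by Proposition~\ref{prop:std}(3). For $L\in\Loc(M\times M)$, the argument for \eqref{eq:fixed} gives
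\[
\Hom(\cK_\infty,L)=\Hom(K_\Delta,L)=H\Gamma(M;\Delta^*L).
\]
Thus $\cK_\infty$ is induced from the trivial local system along the diagonal. It is therefore the bimodule $R$.

For the equivalence it suffices to compare the endomorphisms of the generators. As in \eqref{eq:hom}, this means showing that
\[
\colim_t\Hom(K_\Delta,\cK_t)\longrightarrow\Hom(K_\Delta,\cK_\infty)
\]
is bijective. We have $\Hom(K_\Delta,G)=H\Gamma(M;\Delta^!G)$. The natural map $\Delta^*G\to\Delta^!G$ is an isomorphism when $\Delta$ is noncharacteristic for $G$ \cite[Proposition 5.4.13]{KS}. This holds for $\cK_\infty$. It also holds for $\cK_t$ when $t>0$ is not the period of a closed Reeb orbit, and such $t$ are cofinal because the periods have measure zero. Finally, $\Gamma(M;\Delta^*(-))$ commutes with colimits since $M$ is compact.

Now suppose that $L=|B|$ has finite rank. Then $\Hom(L,-)=H\Gamma(M\times M;L^\vee\otimes-)$ commutes with filtered colimits. Hence $\mathrm{id}_L$ lifts to a map of ind-objects $L\to B$. Its composite with the canonical map $B\to L$ is an endomorphism of $B$ whose colimit is the identity. By the first assertion it is the identity.
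\end{proof}

Convolving any sheaf with a local system on $M\times M$ gives a local system. In particular $T_\infty F=\cK_\infty\circ F$ is a local system. By \eqref{eq:fixed}, it vanishes when $F$ is left orthogonal.

\subsection{Doubling}
For a closed Legendrian $\Lambda\subset ST^*M$, let $\mu\colon\Sh_\Lambda(M)\to\msh(\Lambda)$ be the functor to microsheaves on $\Lambda$.

\begin{theorem}[{\cite{Gui,NS}, \cite[\S4]{KL}}]\label{thm:double}
For small $\epsilon>0$ there is a fully faithful functor $w\colon\msh(\Lambda)\to\Sh_{\Lambda\cup\Lambda_\epsilon}(M)$ such that $w(m)$ microlocalizes to $m$ along $\Lambda$, and
\[
\Hom(w(m),G)\cong\Hom(m,\mu G)\qquad\text{naturally in }G\in\Sh_\Lambda(M).
\]
\end{theorem}

In \cite{KL} the two copies of $\Lambda$ are placed symmetrically. The form above follows by applying $T_{\epsilon/2}$ and Proposition~\ref{prop:std}(2). That paper also assumes $\Lambda$ subanalytic. This is no restriction, because a contact isotopy makes $\Lambda$ real analytic and its quantization transports the statement back.

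Over $\F$, a simple microsheaf exists locally on $\Lambda$ and is unique up to a shift and a unique isomorphism \cite{Gui}. After tensoring with $K$ the shifts are identified by $u$, so the local objects glue. From now on $m\in\msh(\Lambda)$ denotes the resulting object. Its microstalks have rank one, and $\End(m)=H^*(\Lambda)$.

\begin{proposition}\label{prop:sheaf}
Let $\Lambda$ be a closed connected Legendrian.
\begin{enumerate}
\item If $\Lambda$ has no chord of length at most $2\ell$, there is a left orthogonal $F\in\Sh(M)$ with $\End(F)\cong H^*(\Lambda)$ as rings, such that $\End(F)\to\Hom(F,T_tF)$ is bijective for $0\le t<\ell$.
\item If $\Lambda$ has no chords, there is $P\in\Sh_\Lambda(M)$ with $\mu P\cong m$ and $\Hom(P,G)\cong\Hom(m,\mu G)$, naturally in $G\in\Sh_\Lambda(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from $F_\epsilon=w(m)$, which is left orthogonal because $\mu$ kills local systems. As long as $\Lambda_s$ misses $\Lambda$, choose cutoff functions $\chi_s\ge0$ on $ST^*M$, smooth in $s$, equal to $0$ near $\Lambda$ and to $1$ near $\Lambda_s$. Run the isotopy generated by $\chi_sh$ from time $\epsilon$. It carries $F_\epsilon$ to sheaves $F_s\in\Sh_{\Lambda\cup\Lambda_s}(M)$, which are left orthogonal and have endomorphism ring $H^*(\Lambda)$.

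For (1) take $F=F_\ell$. The sets $\Lambda\cup\Lambda_\ell$ and $\Lambda_t\cup\Lambda_{\ell+t}$ are disjoint for $0<t<\ell$, so Proposition~\ref{prop:std}(2) applies.

For (2), require also that $\chi_s$ vanish near $\Lambda_\epsilon$ for $s\ge2\epsilon$, and put $P=\colim_sF_s$. Along the moving copy $\Lambda_s$ we have $|\tau|=h(\xi)$. Hence $P\in\Sh_\Lambda(M)$ by Proposition~\ref{prop:std}(3). For $G\in\Sh_\Lambda(M)$, Proposition~\ref{prop:std}(1) and \eqref{eq:fixed} give $\Hom(P,G)=\Hom(F_\epsilon,G)=\Hom(m,\mu G)$.

It remains to compute $\mu P$. By Proposition~\ref{prop:std}(1), the cone $Z$ of $F_\epsilon\to F_{2\epsilon}$ has $\MS^\infty(Z)\subset\Lambda_\epsilon\cup\Lambda_{2\epsilon}$. Apply the isotopy from time $2\epsilon$ onward to this triangle and take the colimit. That isotopy fixes $F_\epsilon$, so we obtain a triangle $F_\epsilon\to P\to Z_\infty$. Proposition~\ref{prop:std}(3) gives $\MS^\infty(Z_\infty)\subset\Lambda_\epsilon$. Thus $P$ and $F_\epsilon$ have the same microlocalization along $\Lambda$.
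\end{proof}

The following form of Sabloff duality (compare \cite{KL}) is needed only in \S\ref{ss:other}.

\begin{lemma}\label{lem:finite}
Let $\Lambda$ be real analytic and without chords. If $G\in\Sh_\Lambda(M)$ has stalks of finite rank and is left or right orthogonal, then $G=0$.
\end{lemma}

\begin{proof}
The sheaf $G$ is $\R$-constructible \cite[Theorem 8.4.2]{KS}. Let $G^\vee$ be its Verdier dual. For $t>0$ the microsupports of $G$ and $T_tG$ are disjoint at infinity, so $\Hom(G,T_tG)=H\Gamma(M;G^\vee\otimes T_tG)$ by \cite[Proposition 5.4.14]{KS}. Passing to the colimit and using Proposition~\ref{prop:std}(2), we get
\[
\End(G)\cong H\Gamma(M;G^\vee\otimes T_\infty G).
\]
By Verdier duality, the dual of this vector space is $\Hom(T_\infty G,G)$. Either orthogonality assumption makes it vanish.
\end{proof}

\section{Loop homology}\label{s3}

We now use the growth condition to find bimodules of finite rank in $\cT$. Put
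\[
\pi=\pi_1(M),\qquad A_0=H_*(\Omega_0M;\F),\qquad A=H(R)=H_*(\Omega M;\F).
\]
Then $A=A_0\rtimes\pi$, where $\pi$ acts on $A_0$ by conjugation. We need the following structure theorem of F\'elix, Halperin, Lemaire and Thomas, which is reviewed in \cite[\S4]{JM}.

\begin{theorem}[\cite{FHLT,FHT}]\label{thm:FHT}
Let $X$ be a simply connected finite-dimensional CW complex with finite-dimensional mod $2$ homology. If $H_*(\Omega X;\F)$ has polynomial growth, then it is a finitely generated module over a finitely generated central subalgebra.
\end{theorem}

If $M$ is $2$-slow, this applies to the universal cover $\tM$. Indeed, $A_0=H_*(\Omega\tM;\F)$ has finite type, so $H_*(\tM;\F)$ has finite type by the bar spectral sequence. In particular $A_0$ is a finitely generated algebra. Its graded pieces are finite sets, so $\pi$ acts on it through a finite quotient. Hence every $2$-slow manifold has a finite cover satisfying the following condition:
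\begin{itemize}
\item[($*$)] $\pi$ is nilpotent, $A=A_0\otimes\F[\pi]$ as an algebra, and $A_0$ is a finitely generated module over the subalgebra generated by some central elements $z_1,\dots,z_k$.
\end{itemize}

For simply connected spaces, powers of central elements are lifted to Hochschild cohomology or string homology in \cite{BGS,JM}, and Benson, Greenlees and Shamir \cite{BGS} use the associated Koszul bimodules. We follow that idea. A nilpotent group algebra need not be finite over its center, so we also have to lift elements that become central only at a later stage of the construction.

\begin{lemma}\label{lem:lift}
Let $B\in\cT$ and $z\in A$. Suppose that $\ad_z\colon b\mapsto zb-bz$ is nilpotent on $H(B)$. Then, for some $e$, left multiplication by $z^{2^e}$ on $H(B)$ is induced by an endomorphism of the bimodule $B$.
\end{lemma}

\begin{proof}
Let $D$ be the dg algebra of derived endomorphisms of $B$ as a right $R$-module. The left action gives a map $R\to D$, which makes $D$ a bimodule. The exact functor $\mathrm{RHom}_{R^{\mathrm{op}}}(-,B)$ sends $R$ to $B$ and $B$ to $D$. Since $B\in\cT$, the bimodule $D$ is built from $B$ by finitely many cones. Nilpotence of $\ad_z$ on homology passes to cones, so $\ad_z$ is nilpotent on $H(D)$. In characteristic two, $(\ad_z)^{2^i}=\ad_{z^{2^i}}$. So for some $i$ the image $v$ of $z^{2^i}$ is central in $H(D)$.

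View $B$ as a local system of right $R$-modules on the first factor $M$. Its endomorphisms are the global sections of a local system of dg algebras with fiber $D$. There is thus a multiplicative spectral sequence
\[
E_2^p=H^p(M;H(D))\ \Longrightarrow\ \End(B),\qquad 0\le p\le n,
\]
in which $\pi$ acts on $H(D)$ by conjugation. Its edge map $\End(B)\to H(D)$ forgets the left action. The element $v$ is $\pi$-invariant and defines a central class in $E_2^0$. The square of a central class on any page is a cycle, by the Leibniz rule, and is central on the next page. Hence $v^{2^n}$ survives.
\end{proof}

\begin{proposition}\label{prop:koszul}
Assume $(*)$. Let $\Psi$ be an exact functor from $\cT$ to a stable category, and put $X=\Psi(R)$. Suppose that every square matrix $x$ over $\End(X)$ satisfies $x^a=x^b$ for some $0\le a<b$. Then there is $B\in\cT$ of finite rank such that $X$ is a retract of $\Psi(B)$.
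\end{proposition}

\begin{proof}
Starting with $B=R$, we repeatedly replace $B$ by the cone of an endomorphism killed by $\Psi$. Each step replaces $\Psi(B)$ by $\Psi(B)\oplus\Psi(B)$. So $\Psi(B)$ is always a nonempty finite sum of copies of $X$, and each of its endomorphisms satisfies an equation $x^a=x^b$.

We first deal with $\pi$. Suppose that $H(B)\cong A_0\otimes\F[\pi/\nu]$ as an $A$-bimodule, for a normal subgroup $\nu$. This holds initially with $\nu=1$. If $\pi/\nu$ is infinite, then, being finitely generated and nilpotent, it has a central element of infinite order. Lift it to $g\in\pi$. Since $\ad_g=0$ on $H(B)$, Lemma~\ref{lem:lift} gives an endomorphism $y$ inducing $g^{2^e}$. This $y$ is invertible, so $\Psi(y)^c=1$ for some $c\ge1$. Multiplication by $g^{2^ec}-1$ is injective on $H(B)$. Therefore
\[
H(\Cone(y^c-1))\cong A_0\otimes\F[\pi/\nu'],\qquad \nu'=\langle\nu,g^{2^ec}\rangle.
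\]
The Hirsch length of the quotient has dropped. After finitely many steps $\pi/\nu$ is finite, and $H(B)$ is a finitely generated left module over $\F[z_1,\dots,z_k]$.

Next take $i=1,\dots,k$ in turn. Since $z_i$ is central in $A$, the operator $\ad_{z_i}$ is nilpotent on the homology of every object of $\cT$. Lift a power of $z_i$ to an endomorphism $y$ of $B$, choose $a<b$ with $\Psi(y)^a=\Psi(y)^b$, and replace $B$ by $\Cone(y^b-y^a)$. The new homology is an extension of the kernel and the cokernel of a nonzero polynomial in $z_i$ acting on the old homology. So it is still finitely generated over $\F[z_1,\dots,z_k]$, and for each $j\le i$ it is killed by a nonzero polynomial in $z_j$. After the last step it is finite-dimensional.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s4}

\subsection{Chord conjecture for slow manifolds}
We begin with a reduction due to Bro\'ci\'c and Cant.

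\begin{lemma}[\cite{BC}]\label{lem:sub}
Let $q\colon E\to M$ be a submersion of closed connected manifolds. If the chord conjecture holds for $ST^*E$, it holds for $ST^*M$. The same is true of the uniform length bound.
\end{lemma}

\begin{proof}
Pull $h$ back to the coisotropic subbundle $q^*T^*M\subset T^*E$, and extend it to a positive homogeneous Hamiltonian on $T^*E\setminus0$. The extension is constant along the characteristic leaves of $q^*T^*M$. Its flow therefore preserves this subbundle and covers $\phi_t$. The preimage of $\Lambda$ is a closed Legendrian in $ST^*E$, and its chords project to chords of $\Lambda$ of the same length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:sub} we may assume that $M$ satisfies $(*)$. Suppose that no constant $C(\alpha)$ exists. Then for each $j\ge1$ there is a closed connected Legendrian $\Lambda^{(j)}$ with no chord of length at most $2j$. Let $F^{(j)}$ be the sheaf given by Proposition~\ref{prop:sheaf}(1) with $\ell=j$.

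Consider the stable category $\mathcal D=\colim_{j_0}\prod_{j\ge j_0}\Sh(M)$ of sequences of sheaves, taken up to finitely many terms. Its morphism groups are products modulo direct sums. Kernels act on $\mathcal D$ termwise. Put $\mathbf F=(F^{(j)})_j$. Convolution with $\mathbf F$ and Proposition~\ref{prop:diag} give an exact functor
\[
\Psi\colon\cT\simeq\widehat\cT\longrightarrow\Ind(\mathcal D),\qquad B\longmapsto B\circ\mathbf F.
\]
The object $X=\Psi(R)$ is the ind-object $(T_t\mathbf F)_t$. For fixed $t$ we have $\Hom(F^{(j)},T_tF^{(j)})=\End(F^{(j)})$ for all $j>t$. As in \eqref{eq:hom}, we obtain a ring isomorphism
\[
\End(X)\cong\End(\mathbf F)\cong\prod_jH^*(\Lambda^{(j)})\Big/\bigoplus_jH^*(\Lambda^{(j)}).
\]
In particular $X\ne0$.

We check the hypothesis of Proposition~\ref{prop:koszul}. Given $r$, choose $a<b$ such that $x^a=x^b$ for all $r\times r$ matrices over $\F$. The ideal $H^{>0}(\Lambda^{(j)})$ has quotient $\F$, and its $n$th power is zero. So every $r\times r$ matrix over $H^*(\Lambda^{(j)})$ satisfies
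\[
x^{2^na}-x^{2^nb}=(x^a-x^b)^{2^n}=0.
\]
This equation does not depend on $j$, so it holds over $\End(X)$.

Hence $X$ is a retract of $\Psi(L)$ for some $L\in\cT$ of finite rank. By the second assertion of Proposition~\ref{prop:diag}, $X$ is then a retract of the constant ind-object $L\circ\mathbf F$. Each $L\circ F^{(j)}$ is a local system, and each $T_tF^{(j)}$ is left orthogonal. Thus the mapping complex from $T_t\mathbf F$ to $L\circ\mathbf F$ vanishes for every $t$, and so does the one from $X$. This forces $X=0$, a contradiction.
\end{proof}

\subsection{Other examples}\label{ss:other}
Let $M$ be aspherical, and suppose that the closed connected Legendrian $\Lambda$ has no chords. After applying a contact isotopy to $\Lambda$ and to the contact form, we may assume that $\Lambda$ is real analytic. Let $P$ be the sheaf of Proposition~\ref{prop:sheaf}(2).

Let $p\colon N\to M$ be the covering associated with a subgroup of infinite index containing $\pi_\Lambda$. Some component $\Lambda'$ of $p^{-1}\Lambda\subset ST^*N$ maps diffeomorphically onto $\Lambda$. Microlocalization $\Sh_{p^{-1}\Lambda}(N)\to\msh(\Lambda')$ has a left adjoint \cite{NS,KL}. Let $P'$ be its value on $m$. Then
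\begin{equation}\label{eq:orth}
\Hom(P',G)=0\qquad\text{whenever }\MS^\infty(G)\subset p^{-1}\Lambda\setminus\Lambda'.
\end{equation}
In particular $P'$ is left orthogonal. The inclusion $\Loc(N)\subset\Sh(N)$ has a right adjoint, whose counit gives a triangle
\[
L\longrightarrow P'\longrightarrow Q'
\]
with $L$ a local system and $Q'$ right orthogonal.

\begin{lemma}\label{lem:support}
The sheaves $P'$ and $Q'$ lie in $\Sh_{\Lambda'}(N)$ and have microstalks of rank one. If one of them has a vanishing stalk, then all its stalks have finite rank. Neither has compact support.
\end{lemma}

\begin{proof}
The sheaf $p_!P'$ is locally a direct sum over the sheets, so it lies in $\Sh_\Lambda(M)$. For $G\in\Sh_\Lambda(M)$ we have $\Hom(p_!P',G)=\Hom(P',p^*G)=\Hom(m,\mu G)$. Hence $p_!P'\cong P$. The microstalks of $P'$ above a point of $\Lambda$ therefore have total rank one. They are nonzero along $\Lambda'$, since otherwise \eqref{eq:orth} would give $P'=0$. This proves the first assertion for $P'$, and hence for $Q'$.

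Small balls around any two points of $N$ can be joined by a family of balls whose conormals cross $\Lambda'$ finitely often and transversally. By the microlocal Morse lemma, each crossing changes the sections by a microstalk. This gives the second assertion.

Suppose that $G'\in\{P',Q'\}$ has compact support. Since $N$ is noncompact, $G'$ has a vanishing stalk. So $p_!G'=p_*G'$ is a nonzero object of $\Sh_\Lambda(M)$ with stalks of finite rank. By adjunction it is left orthogonal if $G'=P'$ and right orthogonal if $G'=Q'$. This contradicts Lemma~\ref{lem:finite}.
\end{proof}

Let $U\subset N$ be a compact set containing the projection of $\Lambda'$, and let $q\colon\tM\to N$ be the universal covering. Put $\tU=q^{-1}U$, $\tP=q^*P'$ and $\tQ=q^*Q'$. Both sheaves are locally constant outside $\tU$. Call an ordered pair $(C,C')$ of components of $\tM\setminus\tU$, possibly equal, \emph{nested} if there are a deck transformation $g$ of $\tM\to M$ and an open set $O\subset\tM$ such that
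\[
g(\tM\setminus C')\subset O\subset C,\qquad O\text{ and }\tM\setminus O\text{ are contractible.}
\]

\begin{lemma}\label{lem:wall}
If $(C,C')$ is nested, then $\tP$ vanishes on $C'$ or $\tQ$ vanishes on $C$.
\end{lemma}

\begin{proof}
Put $Z=\tM\setminus O$, and let $j\colon O\to\tM$ be the inclusion. Let $E$ and $E'$ be the stalks of $\tP$ on $C$ and $C'$. Then $\tP$ is constant on $O$ with stalk $E$. Since $Z\subset gC'$, the sheaf $g_*\tP$ is constant on $Z$ with stalk $E'$.

Let $G$ be either $\tP$ or the constant sheaf $E_{\tM}$. As $g\tU\subset O$ is disjoint from $\tU$, the set $\MS^\infty(g^*G)$ lies over $p^{-1}\Lambda\setminus\Lambda'$. The sheaf $q_*g^*G$ is locally a product over the sheets, so \eqref{eq:orth} applies to it:
\[
\Hom(g_*\tP,G)=\Hom(P',q_*g^*G)=0.
\]
For both choices of $G$ there is a triangle $\Gamma_ZG\to G\to j_*E_O$. Hence, for both choices,
\[
\Hom(g_*\tP,j_*E_O)\cong\Hom(g_*\tP,\Gamma_ZG)\cong\Hom(E',\Gamma_Z(\tM;G)).
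\]
For $G=E_{\tM}$ the right side vanishes, because $\tM$ and $O$ are contractible. So it also vanishes for $G=\tP$. All $K$-modules are free, so either $E'=0$, or $\Gamma(\tM;\tP)\to\tP_x$ is an isomorphism for $x\in O$.

Since $\tM$ is contractible, the local system $q_!K$ corepresents the stalk on $\Loc(N)$. It follows that $q^*L$ is the constant sheaf with stalk $\Gamma(\tM;\tP)$, and that $q^*L\to\tP$ is evaluation. The second alternative therefore says that $\tQ$ vanishes on $O$, and hence on $C$.
\end{proof}

\begin{proposition}\label{prop:negative}
Let $\Sigma$ be a closed connected manifold of negative sectional curvature, and let $M$ be $\Sigma$ or a circle bundle over $\Sigma$. Let $\Lambda\subset ST^*M$ be a closed connected Legendrian. If the image of $\pi_\Lambda$ in $\pi_1(\Sigma)$ lies in a quasiconvex subgroup $\Pi$ of infinite index, then $\Lambda$ has a chord.
\end{proposition}

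\begin{proof}
Suppose not, and let $N$ correspond to the preimage of $\Pi$ in $\pi_1(M)$. The group $\Pi$ acts cocompactly on a closed convex set $W\subset\widetilde\Sigma$ \cite{Bow}. After replacing $W$ by a metric neighborhood, we may take $\tU$ to be its preimage under $\tM\to\widetilde\Sigma$. This map is a bundle with contractible fibers.

We claim that every pair of components is nested, and it suffices to check this in $\widetilde\Sigma$. For $x\notin W$, let $v_x$ be the gradient of the distance to $W$ at $x$, and put
\[
O_x=\exp_x\{v:\langle v,v_x\rangle>0\}.
\]
The distance to $W$ is convex, so $O_x$ lies in the component of $\widetilde\Sigma\setminus W$ containing $x$. Both $O_x$ and its complement are contractible, and $O_x$ determines an open hemisphere at infinity. Choose $x$ and $x'$ in the two given components. The pairs of attracting and repelling fixed points of elements of $\pi_1(\Sigma)$ are dense in $\partial\widetilde\Sigma\times\partial\widetilde\Sigma$. So some element has its attracting point in the hemisphere of $O_x$ and its repelling point in that of $O_{x'}$. A high power of it maps the complement of $O_{x'}$ into $O_x$. This proves the claim.

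By Lemma~\ref{lem:wall}, either $\tP$ vanishes on all components or $\tQ$ does. So $P'$ or $Q'$ is supported in $U$, contradicting Lemma~\ref{lem:support}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Case (1) is part of Proposition~\ref{prop:negative}.

In case (2), suppose that there is no chord. Take $N=\Sigma\times\R$ and $U=\Sigma\times[-r,r]$. The complement of $\tU$ has two components $C_\pm$. High powers of the monodromy show that $(C_+,C_-)$ and $(C_-,C_+)$ are nested. Neither $P'$ nor $Q'$ vanishes on both ends, so Lemma~\ref{lem:wall} forces them to vanish on a common end. Then $L=0$. Thus $P'=Q'$ is both left and right orthogonal, and its stalks have finite rank by Lemma~\ref{lem:support}.

On the other end, $P'$ is a local system of finite rank, which extends to a local system $V$ on $N$. Right orthogonality gives $\Gamma(N;V^\vee\otimes P')=0$. Left orthogonality and Verdier duality give $\Gamma_c(N;V^\vee\otimes P')=0$. The cone of the map from $\Gamma_c$ to $\Gamma$ is $\Gamma(\Sigma;V^\vee\otimes V)$, so $\End(V)=0$. Hence $P'$ has compact support, contradicting Lemma~\ref{lem:support}.

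In case (3), the tameness theorem \cite{Agol,CG} and the covering theorem \cite{Can} show that the finitely generated group $\pi_\Lambda$ is quasiconvex or is virtually the fiber group of a finite cover of $M$ fibering over $S^1$. In the first situation use (1). In the second, apply (2) to a suitable component of the preimage of $\Lambda$ in that cover, and project the resulting chord.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seifert}]
A finite cover of $M$ is a principal circle bundle over a closed oriented surface $\Sigma$ \cite{Sco}. By Lemma~\ref{lem:sub} we may replace $M$ by this cover. If $\Sigma$ has genus at most one, then $M$ is $2$-slow and Theorem~\ref{thm:main} applies. Otherwise, pull back along a triple cover of $\Sigma$ to make the Euler number divisible by $3$. Then $M=\bar M/(\Z/3)$ for a principal circle bundle $\bar M$, where $\Z/3\subset S^1$. Write $f\colon\bar M\to M$ for the quotient map and $\rho$ for a generator of its deck group. Note that $\rho$ is isotopic to the identity.

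Suppose that a closed connected Legendrian $\Lambda\subset ST^*M$ has no chords. As in \cite{GZ}, we first constrain its topology. The preimage $\bar\Lambda\subset ST^*\bar M$ has no chords either. Put $\bar P=f^*P$ and $\bar m=f^*m$. For $G\in\Sh_{\bar\Lambda}(\bar M)$ we have
\[
\Hom(\bar P,G)=\Hom(P,f_*G)=\Hom(\bar m,\mu G).
\]
By naturality this bijection factors through $\mu\colon\Hom(\bar P,G)\to\Hom(\mu\bar P,\mu G)$. Taking $G=\bar P$, we see that the ring map $\End(\bar P)\to\End(\mu\bar P)=H^*(\bar\Lambda)$ is injective and that both sides have the same finite dimension. So it is an isomorphism, and $\End(\bar P)$ is commutative.

The deck group acts on $\End(\bar P)$. Since $3$ is invertible in $\F$, the invariants are $\End(P)\cong H^*(\Lambda)$. By Proposition~\ref{prop:std}(2) and \eqref{eq:hom}, $\End(\bar P)$ is also the endomorphism ring of the ind-object associated with $\bar P$. Lemma~\ref{lem:isotopy} now shows that $\rho$ acts on this ring by an inner automorphism, hence trivially. Therefore $\dim H^*(\bar\Lambda)=\dim H^*(\Lambda)$.

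The pullback $H^*(\Lambda)\to H^*(\bar\Lambda)$ is injective by transfer, so it is an isomorphism. Thus $\chi(\Lambda)=\chi(\bar\Lambda)=3\chi(\Lambda)$, and $\Lambda$ is a torus or a Klein bottle. The image of $\pi_1(\Lambda)$ in the hyperbolic surface group $\pi_1(\Sigma)$ is virtually abelian, hence cyclic. It is therefore quasiconvex of infinite index, and Proposition~\ref{prop:negative} produces a chord.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem{Arn} V.~I.~Arnol'd, \emph{First steps in symplectic topology}, Russian Math. Surveys 41 (1986).

\bibitem{AI} T.~Asano and Y.~Ike, \emph{Persistence-like distance on Tamarkin's category and symplectic displacement energy}, J. Symplectic Geom. 18 (2020); arXiv:1712.06847.

\bibitem{BGS} D.~J.~Benson, J.~P.~C.~Greenlees and S.~Shamir, \emph{Complete intersections and mod $p$ cochains}, Algebr. Geom. Topol. 13 (2013).

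\bibitem{Bott} R.~Bott, \emph{An application of the Morse theory to the topology of Lie-groups}, Bull. Soc. Math. France 84 (1956).

\bibitem{Bow} B.~H.~Bowditch, \emph{Geometrical finiteness with variable negative curvature}, Duke Math. J. 77 (1995).

\bibitem{BC} F.~Bro\'ci\'c and D.~Cant, \emph{Lengths of Reeb chords and Viterbo restriction}, arXiv:2606.16270.

\bibitem{BCS} F.~Bro\'ci\'c, D.~Cant and E.~Shelukhin, \emph{The chord conjecture for conormal bundles}, Math. Ann. (2025).

\bibitem{CG} D.~Calegari and D.~Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem{Can} R.~D.~Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).

\bibitem{FHLT} Y.~F\'elix, S.~Halperin, J.-M.~Lemaire and J.-C.~Thomas, \emph{Mod $p$ loop space homology}, Invent. Math. 95 (1989).

\bibitem{FHT} Y.~F\'elix, S.~Halperin and J.-C.~Thomas, \emph{Elliptic Hopf algebras}, J. London Math. Soc. 43 (1991).

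\bibitem{FLS} U.~Frauenfelder, C.~Labrousse and F.~Schlenk, \emph{Slow volume growth for Reeb flows on spherizations and contact Bott--Samelson theorems}, J. Topol. Anal. 7 (2015).

\bibitem{Gui} S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).

\bibitem{GKS} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

\bibitem{GS} S.~Guillermou and P.~Schapira, \emph{Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, arXiv:1106.1576.

\bibitem{GZ} K.~Guo and Z.~Zhou, \emph{The Arnol'd chord conjecture for $ST^*T^3$}, arXiv:2606.15318.

\bibitem{HSW} M.~Hu, V.~Shende and D.~Wang, \emph{A proper dg algebra which does not cogenerate}, arXiv:2609.34193.

\bibitem{HT} M.~Hutchings and C.~H.~Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions, II}, Geom. Topol. 17 (2013).

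\bibitem{JM} J.~D.~S.~Jones and J.~McCleary, \emph{String homology, and closed geodesics on manifolds which are elliptic spaces}, arXiv:1409.8643.

\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem{Kuo} C.~Kuo, \emph{Wrapped sheaves}, Adv. Math. 415 (2023).

\bibitem{KL} C.~Kuo and W.~Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.

\bibitem{Moh} K.~Mohnke, \emph{Holomorphic disks and the chord conjecture}, Ann. of Math. 154 (2001).

\bibitem{NS} D.~Nadler and V.~Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem{Sco} P.~Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc. 15 (1983).

\bibitem{She} E.~Shelukhin, \emph{On orderability and the chord conjecture}, arXiv:2608.10493.

\bibitem{Tam} D.~Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.

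\bibitem{Zho} Z.~Zhou, \emph{On the minimal symplectic area of Lagrangians}, J. Symplectic Geom. 20 (2022).

\end{thebibliography}

\end{document}
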